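# W*-SUPERRIGIDITY OF t-RIGID HYPERBOLIC GROUPS AND THE SYMMETRY GROUPS OF THEIR FACTORS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call a group $\Gamma$ *t-rigid* if $H^1(\Gamma,\pi)=0$ for every tempered unitary representation $\pi$. We prove that if $\Gamma$ is a t-rigid hyperbolic group which is RFRS in the sense of Agol, then any isomorphism between an amplification of $L\Gamma$ and the factor of a torsion-free group is given by a group isomorphism, a character and a unitary. Thus $\mathcal F(L\Gamma)=\{1\}$, $\mathrm{Out}(L\Gamma)=\mathrm{Char}(\Gamma)\rtimes\mathrm{Out}(\Gamma)$, and $C^*_r(\Gamma)$ determines $\Gamma$ among all countable groups. A Gromov random group of density $0<d<1/6$ has a finite index subgroup of this kind. These subgroups have the Haagerup property and contain no commuting non-amenable subgroups. We also obtain a Kurosh theorem for free products of such factors, and Haagerup factors with any prescribed countable fundamental group.

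**Content**

0. Introduction
1. Deformation/rigidity without property (T)
2. Small automorphisms are characters
3. Matching the gradings
4. Passing to the limit: superrigidity
5. Free products: factors with prescribed $\mathcal F(M)$

Appendix: Random groups are t-rigid

## 0. Introduction.

We prove in this paper that a large class of hyperbolic groups without property (T) can be recovered from their von Neumann algebras, and we calculate the symmetry groups of these algebras.

Ioana, Peterson and Popa ([IPP]) gave the first complete calculations of outer automorphism groups of II$_1$ factors. Their factors are built for the purpose, out of subalgebras with the relative property (T). Behind that work lies the problem, going back to Connes ([C]), of finding what the factor $L\Gamma$ of a naturally occurring group remembers about $\Gamma$, and what its symmetries are.

The answer can be "very little": the free group factors are all isomorphic ([OA1]), and even property (T) groups can have isomorphic factors (see [Z]). On the other hand, groups determined by their factor were found in [IPV], [BV], [CIOS], and recently among lattices with property (T) ([OA2]) and mapping class groups ([MCG]). To our knowledge, all the examples in the literature contain either an infinite subgroup with the relative property (T) or two commuting non-amenable subgroups. A cubulated hyperbolic group contains neither.

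The following condition will replace these two sources of rigidity. A unitary representation is *tempered* if it is weakly contained in the regular representation $\lambda$. A finitely generated group $\Gamma$ is *t-rigid* if $H^1(\Gamma,\pi)=0$ for all tempered $\pi$. For finitely presented groups this says that the $\ell^2$-Laplacian on $1$-cochains is invertible. It is compatible with the Haagerup property.

Following Agol ([A1]), $\Gamma$ is *RFRS* if it has a chain of finite index normal subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ with trivial intersection, such that $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(\Gamma_i,\mathbb Q)$ for all $i$. Such groups are torsion-free. We write $u_g$ and $v_k$ for the canonical unitaries of $L\Gamma$ and $L\Lambda$.

**0.1. Theorem.** *Let $\Gamma$ be a non-trivial t-rigid RFRS hyperbolic group. Let $\Lambda$ be a countable group that is torsion-free or, more generally, whose non-trivial elements of finite order have amenable centralizers. If $\theta:L\Lambda\to(L\Gamma)^t$ is an isomorphism, for some $t>0$, then $t=1$ and there exist an isomorphism $\delta:\Lambda\to\Gamma$, a character $\gamma$ of $\Lambda$ and a unitary $w\in L\Gamma$ such that*
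$$\theta(v_k)=\gamma(k)\,w\,u_{\delta(k)}\,w^*,\qquad \forall k\in\Lambda .$$
*In particular, $\mathcal F(L\Gamma)=\{1\}$ and $\mathrm{Out}(L\Gamma)=\mathrm{Char}(\Gamma)\rtimes\mathrm{Out}(\Gamma)$.*

Free groups are hyperbolic and RFRS, so by [OA1] t-rigidity cannot be omitted. At the C\*-level no assumption on $\Lambda$ is needed:

**0.2. Corollary.** *If $\Gamma$ is as in 0.1 and $\Lambda$ is any countable group with $C^*_r(\Lambda)\simeq C^*_r(\Gamma)$, then $\Lambda\simeq\Gamma$.*

Recall that a group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated hyperbolic groups are virtually RFRS ([A1], [A2], [HW]). We show in the Appendix that t-rigidity is a generic property, and obtain:

**0.3. Theorem.** *$1^\circ$. Every infinite t-rigid cubulated hyperbolic group has a finite index subgroup all of whose finite index subgroups satisfy the conclusions of 0.1 and 0.2.*

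*$2^\circ$. Let $m\ge2$ and $0<d<1/6$. With overwhelming probability, a random group on $m$ generators at density $d$ is an infinite t-rigid cubulated hyperbolic group.*

So, in this model, almost every finitely presented group has a finite index subgroup that is determined by its factor among torsion-free groups, and by its reduced C\*-algebra among all countable groups. These subgroups are finitely presented and residually finite, and they have the Haagerup property ([NR]).

The first step of the proof is a version without property (T) of Connes' countability theorem ([C]). It does not require hyperbolicity.

**0.4. Theorem.** *Let $\Gamma$ be an infinite t-rigid group with the rapid decay property, whose non-trivial elements have amenable centralizers. Then $\mathrm{Char}(\Gamma)$ is an open subgroup of $\mathrm{Out}(L\Gamma)$. If moreover $\Gamma$ has finite abelianization, then $\mathrm{Out}(L\Gamma)$ is countable.*

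An automorphism $\theta$ close to the identity gives a representation $\xi\mapsto\theta(u_g)\xi u_g^*$ with an almost invariant vector. This representation need not be tempered on the complement of that vector. We show in Section 1 that it becomes so in the limit $\theta\to\mathrm{id}$. The usual construction of harmonic cocycles from almost invariant vectors (see [Sh]) then produces a cocycle in a tempered representation, unless $\theta$ is a character up to an inner automorphism.

In Section 2 we apply this to the comultiplication of $L\Lambda$, a tool from [IPV], and find that small characters of $\Gamma$ are also characters of $\Lambda$. The RFRS condition allows us to iterate. In this way we match the gradings of the factor by the finite groups $\Gamma/\Gamma_i$ with gradings by quotients of $\Lambda$ (Section 3). Each step requires a new unitary conjugation, and there is no apparent reason for these to converge. Convergence is obtained in Section 4 from the theorem of Popa and Vaes on normalizers ([PV]), applied to a profinite action as in [OP].

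The same first step shows that t-rigidity can replace w-rigidity in the Kurosh theorem of [IPP]:

**0.5. Theorem.** *$1^\circ$. Let $\{M_i\}_{i\in I}$, $\{N_j\}_{j\in J}$ be non-empty countable families of amplifications of factors of non-trivial torsion-free t-rigid hyperbolic groups. If $\theta:*_iM_i\to(*_jN_j)^t$ is an isomorphism, then there is a bijection $\pi:I\to J$ such that $\theta(M_i)$ is unitarily conjugate to $N_{\pi(i)}^t$ for all $i$.*

*$2^\circ$. If $\Gamma$ is as in 0.1 and $S\subset\mathbb R_+^*$ is a countable subgroup, then $*_{s\in S}(L\Gamma)^s$ has fundamental group $S$. If $\Gamma$ is cubulated, this factor has the Haagerup property.*

Two limitations should be stated. We do not know whether the assumption on the torsion of $\Lambda$ in 0.1 can be removed. We also do not know whether a random group itself, rather than a finite index subgroup, is determined by its factor.

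## 1. Deformation/rigidity without property (T)

**1.1. Tempered representations.** A representation $\pi$ of $\Gamma$ is tempered iff $\|\pi(x)\|\le\|\lambda(x)\|$ for all $x\in\mathbb C\Gamma$. This property passes to subrepresentations, direct sums and ultraproducts. It also passes to induced representations, so by Shapiro's lemma finite index subgroups of t-rigid groups are t-rigid.

An infinite amenable group has $H^1(\Gamma,\lambda)\ne0$, so infinite t-rigid groups are non-amenable. Hence, if $\mu$ is the uniform probability on a finite symmetric generating set $S$, then $\kappa=\|\lambda(\mu)\|<1$.

The group $\Gamma$ has the *rapid decay property* (RD) if there is a polynomial $C$ such that $\|\lambda(x)\|\le C(r)\|x\|_2$ whenever $x$ is supported on the ball $B_r$. Hyperbolic groups have RD ([J], [dH]). The next lemma is a variant of the criterion in [CHH].

**1.1.1. Lemma.** *Assume $\Gamma$ has RD. Let $\pi$ be a unitary representation such that, for every unit vector $\xi$, there are diagonal coefficients $\varphi,\psi$ of vectors of norm $\le 1$ in tempered representations with*
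$$|\langle\pi(g)\xi,\xi\rangle|^2\le|\varphi(g)\psi(g)|,\qquad\forall g\in\Gamma .$$
*Then $\pi$ is tempered.*

*Proof.* For $x$ supported on $B_r$ we have $|\sum_g x(g)\varphi(g)|\le\|\lambda(x)\|\le C(r)\|x\|_2$. Thus $\sum_{B_r}|\varphi|^2\le C(r)^2$, and likewise for $\psi$. By Cauchy–Schwarz, $\sum_{g\in B_r}|\langle\pi(g)\xi,\xi\rangle|^2\le C(r)^2$.

Let $x$ be supported on $B_r$ and put $y=x^*x$. Then for all $k$,
$$\|\pi(x)\xi\|^{2k}\le\langle\pi(y^k)\xi,\xi\rangle\le C(2kr)\|y^k\|_2\le C(2kr)\|\lambda(x)\|^{2k}.$$
Taking roots and letting $k\to\infty$ gives $\|\pi(x)\xi\|\le\|\lambda(x)\|$. $\square$

**1.2. Local rigidity.** Let $(P,\tau)$ be a tracial von Neumann algebra. We say that a morphism $\rho:\Gamma\to\mathcal U(P)$ is *tempered* if the representation $\mathrm{Ad}\,\rho$ on $L^2(P)\ominus\mathbb C1$ is tempered. Convergence of automorphisms always means pointwise convergence in $\|\cdot\|_2$.

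**1.2.1. Theorem.** *Let $\Gamma$ be an infinite t-rigid group with RD, and let $\rho:\Gamma\to\mathcal U(P)$ be tempered. Let $\beta_n\in\mathrm{Aut}(P,\tau)$ converge to the identity. Then for all large $n$ there exist $w_n\in\mathcal U(P)$ and $\chi_n\in\mathrm{Char}(\Gamma)$ such that $\|w_n-1\|_2\to0$ and*
$$\beta_n(\rho(g))=\chi_n(g)\,w_n\rho(g)w_n^*,\qquad\forall g\in\Gamma .$$

Put $\rho_n=\beta_n\circ\rho$, which is again tempered. Define a representation $\pi_n$ on $L^2(P)$ by $\pi_n(g)\xi=\rho_n(g)\xi\rho(g)^*$. Fix a free ultrafilter $\omega$, and let $\pi$ be the ultraproduct of the $\pi_n$, acting on the Hilbert space ultrapower $\mathcal H$ of $L^2(P)$. The vector $1$ is $\pi$-invariant.

**1.2.2. Lemma.** *The restriction of $\pi$ to $\mathcal H\ominus\mathbb C1$ is tempered.*

*Proof.* Let $\mathcal H_b\subset\mathcal H$ be the closure of the set of sequences that are bounded in operator norm. It is $\pi$-invariant. If $(x_n)_n$ is such a sequence, then $\|(\rho_n(g)-\rho(g))x_n\|_2\to0$. So on $\mathcal H_b$ the representation $\pi$ agrees with the ultrapower of $\mathrm{Ad}\,\rho$, and is therefore tempered on $\mathcal H_b\ominus\mathbb C1$.

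To treat $\mathcal H\ominus\mathcal H_b$, we first note that for $\xi\in L^2(P)$ and $a,b\in\mathcal U(P)$,
$$|\langle a\xi b^*,\xi\rangle|^2\le\big\langle a|\xi^*|a^*,|\xi^*|\big\rangle\,\big\langle b|\xi|b^*,|\xi|\big\rangle .\tag{1.2.3}$$
Indeed, if $\xi=v|\xi|$ is the polar decomposition, then $\xi=|\xi^*|^{1/2}v|\xi|^{1/2}$. Hence $\langle a\xi b^*,\xi\rangle=\tau(v^*XvY)$, where $X=|\xi^*|^{1/2}a|\xi^*|^{1/2}$ and $Y=|\xi|^{1/2}b^*|\xi|^{1/2}$. The right side of (1.2.3) is $\|X\|_2^2\|Y\|_2^2$.

Now let $\xi=(\xi_n)_n$ be a unit vector orthogonal to $\mathcal H_b$, with $\xi_n=v_n|\xi_n|$. Then
$$\tau(|\xi_n^*|)=\tau(|\xi_n|)=\langle\xi_n,v_n\rangle\to0\quad\text{along }\omega .$$
So $(|\xi_n^*|)_n$ and $(|\xi_n|)_n$ are unit vectors orthogonal to $1$. Their coefficients $\varphi,\psi$, for the ultraproducts of $\mathrm{Ad}\,\rho_n$ and of $\mathrm{Ad}\,\rho$ respectively, thus come from tempered representations. By (1.2.3) we have $|\langle\pi(g)\xi,\xi\rangle|^2\le\varphi(g)\psi(g)$, and 1.1.1 applies. $\square$

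*Proof of Theorem 1.2.1.* Since $\omega$ is arbitrary, it is enough to prove the statement for $\omega$-almost all $n$.

Fix $\kappa<\kappa'<1$ and let $p_n$ be the spectral projection of $\pi_n(\mu)$ for $[\kappa',1]$. Since $\langle\pi_n(\mu)1,1\rangle\to1$, we have $\|p_n1-1\|_2\to0$. If $p_n$ had rank at least $2$ for $\omega$-almost all $n$, its range would contain a unit vector $\eta_n\perp1$. Then $\eta=(\eta_n)_n$ would satisfy $\langle\pi(\mu)\eta,\eta\rangle\ge\kappa'$, contradicting 1.2.2. So $p_n$ has rank one. The vector $\xi_n=p_n1/\|p_n1\|_2$ is an eigenvector of $\pi_n(\mu)$, and $\xi_n\to1$.

Put
$$c_n(g)=\langle\pi_n(g)\xi_n,\xi_n\rangle,\qquad b_n(g)=(1-p_n)\pi_n(g)\xi_n,\qquad\varepsilon_n=\max_{s\in S}\|b_n(s)\|_2 .$$
Then $c_n(g)\to1$ and $\sum_{s\in S}b_n(s)=0$. Moreover,
$$b_n(gh)=c_n(h)b_n(g)+(1-p_n)\pi_n(g)b_n(h).\tag{1.2.4}$$
In particular $\|b_n(g)\|_2\le|g|\varepsilon_n$.

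Suppose that $\varepsilon_n>0$ for $\omega$-almost all $n$. Then $b(g)=(b_n(g)/\varepsilon_n)_n$ lies in $\mathcal H\ominus\mathbb C1$, and by (1.2.4) $b$ is a cocycle. It is non-zero and satisfies $\sum_sb(s)=0$. By 1.2.2 and t-rigidity, $b(g)=\pi(g)\eta-\eta$ for some $\eta\perp1$. But then $\pi(\mu)\eta=\eta$, so $\eta=0$ and $b=0$, a contradiction.

Thus $\varepsilon_n=0$, which means that $\rho_n(g)\xi_n=\chi_n(g)\xi_n\rho(g)$ for a character $\chi_n$. It follows that $|\xi_n|$ is $\mathrm{Ad}\,\rho$-invariant. As $\rho$ is tempered and $\Gamma$ is non-amenable, $|\xi_n|=1$. So $w_n=\xi_n$ is a unitary. $\square$

## 2. Small automorphisms are characters

**2.1. Bimodules from representations.** We say that a group has *amenable centralizers* if the centralizer of each non-trivial element is amenable. A non-amenable group $\Lambda$ with this property is ICC. Its conjugation representation on $\ell^2(\Lambda\setminus\{e\})$ is a sum of quasi-regular representations with amenable stabilizers, hence is tempered.

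For $\gamma\in\mathrm{Char}(\Lambda)$, let $\sigma_\gamma$ be the automorphism $v_k\mapsto\gamma(k)v_k$ of $N=L\Lambda$. By the ICC property, $\sigma_\gamma$ is outer unless $\gamma=1$.

A representation $\pi$ of $\Lambda$ on $\mathcal K$ defines the $N$-bimodule $H_\pi=\mathcal K\otimes\ell^2\Lambda$, with
$$v_k(\eta\otimes\delta_l)v_m=\pi(k)\eta\otimes\delta_{klm}.$$
If $\pi$ is tempered, then $H_\pi$ is *weakly coarse*, i.e. weakly contained in $L^2(N)\otimes L^2(N)$. Amplifications of weakly coarse bimodules are weakly coarse. On a weakly coarse $L\Gamma$-bimodule, the representation $\xi\mapsto u_g\xi u_g^*$ is tempered.

Let $\Delta:N\to N\overline\otimes N$ be the comultiplication $\Delta(v_k)=v_k\otimes v_k$. For $\theta\in\mathrm{Aut}(N)$, denote by $K_\theta$ the $N$-bimodule $L^2(N\overline\otimes N)$ with left action $(\theta\otimes\mathrm{id})\Delta$ and right action $\Delta$. The unitary $\eta\otimes\delta_l\mapsto(\eta\otimes1)\Delta(v_l)$ shows that
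$$K_\theta\simeq H_{\pi_\theta},\qquad\text{where }\pi_\theta(k)\eta=\theta(v_k)\eta v_k^*,\quad \eta\in L^2(N).\tag{2.1.1}$$

**2.1.2. Lemma.** *Let $\Lambda$ be ICC. If $K_\theta$ has a non-zero sub-bimodule of finite right $N$-dimension, then $\theta=\mathrm{Ad}(y)\circ\sigma_\gamma$ for some $y\in\mathcal U(N)$ and $\gamma\in\mathrm{Char}(\Lambda)$.*

*Proof.* By (2.1.1), there is a non-zero projection $E\in\mathcal B(L^2(N))\overline\otimes N$ of finite trace that commutes with all $\pi_\theta(k)\otimes v_k$. Then $(\mathrm{id}\otimes\tau)(E)$ is a non-zero trace class operator commuting with $\pi_\theta(\Lambda)$. So $\pi_\theta$ has a finite dimensional subrepresentation $\pi_0$.

Arrange an orthonormal basis of this subrepresentation as a row $\eta=(\eta_1,\dots,\eta_n)$. Then $\theta(v_k)\eta=\eta(\pi_0(k)\otimes v_k)$. Hence $|\eta|\in M_n(L^2(N))$ commutes with all $\pi_0(k)\otimes v_k$. The norms of its Fourier coefficients are constant on conjugacy classes, so $|\eta|$ is a scalar matrix. By orthonormality, $\eta_i^*\eta_j=\delta_{ij}$. Since $N$ is finite, $n=1$ and $y=\eta_1$ is a unitary. $\square$

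**2.2. Comparing two group structures.**

**2.2.1. Theorem.** *Let $\Gamma,\Lambda$ be non-amenable groups with amenable centralizers, and assume $\Gamma$ is t-rigid with RD. If $N=L\Lambda$ is stably isomorphic to $M=L\Gamma$, then*
$$\{\mathrm{Ad}(y)\circ\sigma_\gamma\mid y\in\mathcal U(N),\ \gamma\in\mathrm{Char}(\Lambda)\}$$
*is an open subgroup of $\mathrm{Aut}(N)$.*

*Proof.* Let $\theta_n\to\mathrm{id}$. We must show that $\theta_n$ has the stated form for large $n$.

Write $M=pM_r(N)p$, and apply $\Delta$ and $\beta_n=\theta_n\otimes\mathrm{id}$ entrywise to matrices. Put
$$\tilde p=\Delta(p),\qquad P=\tilde pM_r(N\overline\otimes N)\tilde p,\qquad\rho(g)=\Delta(u_g).$$
As an $M$-bimodule, $L^2(P)$ is an amplification of $K_{\mathrm{id}}$. The representation $\pi_{\mathrm{id}}$ is the sum of the trivial representation and a tempered one. So by (2.1.1), $L^2(P)\ominus L^2(\Delta(M))$ is weakly coarse. Since $\Gamma$ also has amenable centralizers, $\rho$ is tempered.

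Choose unitaries $z_n\in M_r(N\overline\otimes N)$ with $\|z_n-1\|_2\to0$ and $z_n\beta_n(\tilde p)z_n^*=\tilde p$. Apply 1.2.1 to the restrictions of $\mathrm{Ad}(z_n)\circ\beta_n$ to $P$. For large $n$, the element $\zeta=z_n^*w_n\neq0$ satisfies
$$\beta_n(\Delta(x))\,\zeta=\zeta\,\Delta(\sigma_{\chi_n}(x)),\qquad\forall x\in M .$$
Thus the $M$-bimodule obtained by amplifying $K_{\theta_n}$ has a non-zero sub-bimodule of finite right dimension. Amplifying back, so does $K_{\theta_n}$, and 2.1.2 applies. $\square$

Taking $\Lambda=\Gamma$ proves Theorem 0.4, since an open subgroup of the Polish group $\mathrm{Aut}(L\Gamma)$ has countable index.

## 3. Matching the gradings

Throughout this section $\Gamma$ is as in 0.1, with RFRS chain $\{\Gamma_i\}_i$. The group $\Lambda$ has amenable centralizers, and $N=L\Lambda$ is identified with $M^t$, where $M=L\Gamma$. Finite index subgroups of $\Gamma$ and $\Lambda$ satisfy the assumptions of 2.2.1 on the groups.

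**3.1. Links.** Take an integer $r>t+1$ and orthogonal projections $e,f\in M_r(M)$, with $f=e_{11}$ and $(\mathrm{Tr}\otimes\tau)(e)=t$. We view $N=eM_r(M)e$ and $M=fM_r(M)f$ as corners of
$$\mathcal L=(e+f)M_r(M)(e+f),$$
and put $X=e\mathcal Lf$.

A *link* between finite index subgroups $\Lambda'\subset\Lambda$ and $\Gamma'\subset\Gamma$ is a subfactor $\mathcal L'\subset\mathcal L$ containing $e,f$, with $e\mathcal L'e=L\Lambda'$ and $f\mathcal L'f=L\Gamma'$. Its corner $X'=e\mathcal L'f$ generates $\mathcal L'$, and contains a finite family $\{x_j\}_j$ with $\sum_jx_jx_j^*=e$. We use two elementary facts.

*(a)* Every automorphism of $L\Gamma'$ extends to an automorphism of $\mathcal L'$ fixing $e$ and $f$. If a sequence of automorphisms tends to the identity, the extensions can be chosen to do the same.

Indeed, view $\mathcal L'$ as a corner of $M_r(L\Gamma')$, extend entrywise, and correct by a unitary that brings $e$ back.

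*(b)* If $\alpha\in\mathrm{Aut}(\mathcal L')$ fixes $e$ and is the identity on $L\Gamma'$, then $\alpha=\mathrm{Ad}(y+f)$ for a unitary $y\in L\Lambda'$.

Indeed, $y=\sum_j\alpha(x_j)x_j^*$ satisfies $\alpha(x)=yx$ for all $x\in X'$. The same holds with the two corners interchanged.

Call $\alpha\in\mathrm{Aut}(\mathcal L')$ a *lift* of $\chi\in\mathrm{Char}(\Gamma')$ if it restricts to $\sigma_\chi$ on $L\Gamma'$ and to some $\sigma_\gamma$ on $L\Lambda'$. By (b), the character $\gamma=\gamma(\chi)$ depends only on $\chi$, and two lifts of $\chi$ differ on $X'$ by a scalar.

**3.2. One step.**

**3.2.1. Lemma.** *Let $\mathcal L'$ be a link between $\Lambda'$ and $\Gamma'$. Let $\Gamma''\subset\Gamma'$ be a finite index subgroup containing the kernel of $\Gamma'\to H_1(\Gamma',\mathbb Q)$, and let $D$ be the dual of $\Gamma'/\Gamma''$. Then there is an action $\tilde\sigma$ of $D$ on $\mathcal L'$ such that each $\tilde\sigma_\chi$ is a lift of $\chi$.*

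*Its fixed point algebra $\mathcal L''$ is a link between $\Gamma''$ and a finite index subgroup $\Lambda''\subset\Lambda'$. The spectral subspaces of $D$ in $X'$ are the $X''u_h$, $h\in\Gamma'/\Gamma''$, where $X''=e\mathcal L''f$.*

*Proof.* The identity component $T$ of $\mathrm{Char}(\Gamma')$ is a torus, and it contains $D$ by the assumption on $\Gamma''$. The $\chi\in T$ that have a lift form a subgroup. By 3.1(a) and Theorem 2.2.1, this subgroup contains a neighborhood of $1$. So every $\chi\in T$ has a lift.

The lifts form a central extension of $T$ by $\mathbb T$. Its commutator map $c:T\times T\to\mathbb T$ is bimultiplicative. If $\chi^n=1$ and $\chi'\in T$, write $\chi'=\psi^n$ with $\psi\in T$. Then $c(\chi,\chi')=c(\chi^n,\psi)=1$. So the extension is abelian over the finite group $D$. Since $\mathbb T$ is divisible, it splits over $D$. This gives $\tilde\sigma$.

The diagonal corners of $\mathcal L''$ are $L\Gamma''$ and $L\Lambda''$, where $\Lambda''=\bigcap_{\chi\in D}\ker\gamma(\chi)$. Both are factors. Right multiplication by the $u_h$, $h\in\Gamma'$, permutes transitively the spectral subspaces of $X'$. So these are the $X''u_h$, and $X''\ne0$. Hence $\mathcal L''$ is a factor. $\square$

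**3.3. The tower.** Starting from $\mathcal L_0=\mathcal L$, Lemma 3.2.1 produces links $\mathcal L_0\supset\mathcal L_1\supset\cdots$ between subgroups $\Lambda_i$ and the $\Gamma_i$. Put $X_i=e\mathcal L_if$. Since $X=X_iM$ and $X_i^*X_i\subset L\Gamma_i$, we have orthogonal decompositions
$$X=\bigoplus_{g\in\Gamma/\Gamma_i}X_iu_g,\tag{3.3.1}$$
each refining the previous one.

**3.3.2. Proposition.** *For every $i$ and every $k\in\Lambda$ there exists $g\in\Gamma$ with $v_kX_i=X_iu_g$. In particular, $\Lambda_i$ is normal in $\Lambda$.*

*Proof.* The case $i=0$ is trivial. Assume $v_kX_i=X_iu_g$. Then $\alpha=\mathrm{Ad}(v_k+u_g)$ preserves $X_i$, hence $\mathcal L_i$. In particular $k$ normalizes $\Lambda_i$.

Let $\tilde\sigma$ be the action of $D=\widehat{\Gamma_i/\Gamma_{i+1}}$ on $\mathcal L_i$, and let $\chi\in D$. Since $\Gamma_{i+1}$ is normal in $\Gamma$, the character $\chi'=\chi\circ\mathrm{Ad}(g)$ belongs to $D$. The automorphism $\alpha^{-1}\tilde\sigma_\chi\alpha$ is a lift of $\chi'$. So on $X_i$ it equals $z(\chi)\tilde\sigma_{\chi'}$, for a scalar $z(\chi)$.

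Therefore $\tilde\sigma_\chi(\alpha(x))=z(\chi)\alpha(x)$ for all $x\in X_{i+1}$. In other words, $\alpha(X_{i+1})$ lies in a single spectral subspace $X_{i+1}u_h$, and $v_kX_{i+1}\subset X_{i+1}u_{hg}$. Left multiplication by $v_k$ is a bijection of $X$ that commutes with the right action of $M$. So by (3.3.1) the inclusion is an equality. $\square$

## 4. Passing to the limit: superrigidity

**4.1. Normalizers.** We write $A\prec B$ if a corner of $A$ embeds into $B$ in the sense of Popa ([P]). Equivalently, there is no net of unitaries $a_n\in A$ with $\|E_B(x^*a_ny)\|_2\to0$ for all $x,y$. We need the following case of Theorem 1.4 in [PV].

**4.1.1. Theorem** ([PV]). *Let a non-elementary hyperbolic group $\Gamma$ act on an amenable tracial von Neumann algebra $B$, preserving the trace. Let $q\in B\rtimes\Gamma$ be a projection and $A\subset q(B\rtimes\Gamma)q$ an amenable von Neumann subalgebra. Then either $A\prec B$, or the normalizer of $A$ generates an amenable algebra.*

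Let $\Gamma,\Lambda,\theta$ be as in 0.1, and identify $N=L\Lambda$ with $M^t$ through $\theta$. Take $B=M_r(\mathbb C)$ with the trivial action and $A=L\langle k\rangle$. Theorem 4.1.1 then shows that every $k\in\Lambda$ of infinite order has amenable centralizer. So $\Lambda$ has amenable centralizers and Section 3 applies. We keep its notation.

**4.2. Existence of a homogeneous vector.**

**4.2.1. Proposition.** *There exist $g_i\in\Gamma$ such that $Y=\bigcap_iL^2(X_iu_{g_i})$ is non-zero.*

*Proof.* Let $K=\varprojlim\Gamma/\Gamma_i$, with its Haar measure and the left translation action of $\Gamma$. Put
$$A=L^\infty(K),\qquad A_i=\ell^\infty(\Gamma/\Gamma_i)\subset A,\qquad\mathcal P=M_r(A\rtimes\Gamma)=M_r(A)\rtimes\Gamma .$$
We identify $A\rtimes\Gamma$ with $f\mathcal Pf$. Note that $A_i$ commutes with $L\Gamma_i$.

Choose $\{x_j\}_j\subset X_i$ with $\sum_jx_jx_j^*=e$, and set $\iota(a)=\sum_jx_jax_j^*$ for $a\in A_i$. This is the unique element of $e\mathcal Pe$ such that
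$$\iota(a)x=xa,\qquad\forall x\in X_i.\tag{4.2.2}$$
By uniqueness, these maps are compatible as $i$ varies, and they are $*$-morphisms. They preserve the normalized traces, so they extend to an embedding $\iota:A\to e\mathcal Pe$.

If $v_kX_i=X_iu_g$, then (4.2.2) gives $v_k\iota(a)v_k^*=\iota(u_gau_g^*)$ for $a\in A_i$. By 3.3.2, $\Lambda$ thus normalizes $\iota(A)$. As $N$ is non-amenable, 4.1.1 gives $\iota(A)\prec M_r(A)$. The set $X$ generates $e\mathcal P$ as a right $M_r(A)$-module. Hence there are a finite set $F\subset X$ and $c>0$ such that
$$\sum_{x,y\in F}\|E_A(x^*\iota(a)y)\|_2^2\ge c,\qquad\forall a\in\mathcal U(A).\tag{4.2.3}$$

Fix $i$, and write $x=\sum_gx_g$ for the decomposition (3.3.1) of $x\in X$. For $a\in A_i$, (4.2.2) gives $\iota(a)y_g=y_g\,u_g^*au_g$. Since $E_A$ restricts to the trace on $M$,
$$E_A(x^*\iota(a)y)=\sum_{g\in\Gamma/\Gamma_i}\langle y_g,x_g\rangle\,u_g^*au_g .$$
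Now average (4.2.3) over all $a\in A_i$ with values $\pm1$. The group $\Gamma/\Gamma_i$ acts freely on itself, so the cross terms vanish and
$$c\le\sum_{x,y\in F}\sum_g|\langle y_g,x_g\rangle|^2\le\Big(\sum_{y\in F}\|y\|_2^2\Big)\sum_{x\in F}\max_g\|x_g\|_2^2 .$$

The decompositions refine each other, so $\max_g\|x_g\|_2$ decreases with $i$. Hence there are $c'>0$ and $x\in F$ such that $\max_g\|x_g\|_2\ge c'$ at every level $i$. By König's lemma, there is a decreasing sequence of cosets $g_i\Gamma_i$ with $\|x_{g_i}\|_2\ge c'$. The $x_{g_i}$ are the projections of $x$ on the decreasing subspaces $L^2(X_iu_{g_i})$. So they converge to a non-zero vector of $Y$. $\square$

**4.3. Proofs of the main statements.**

*Proof of Theorem 0.1.* If $\xi,\xi'\in Y$, then $\xi^*\xi'\in\bigcap_iL^1(L\Gamma_i)=\mathbb Cf$. So every unit vector of $Y$ is a partial isometry with initial projection $f$, and orthogonal vectors have orthogonal ranges. In particular $\dim Y\le t$.

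Let $\Lambda_\infty=\bigcap_i\Lambda_i$. Left multiplication by $\Lambda_\infty$ preserves $Y$. As $L^2(X)$ is a normal $L\Lambda$-module, we get a finite dimensional subrepresentation of a multiple of the regular representation of $\Lambda_\infty$. So $\Lambda_\infty$ is finite. It is normal in the ICC group $\Lambda$, hence trivial.

Fix a unit vector $\xi\in Y$. Then $\xi\xi^*\in\bigcap_iL\Lambda_i=\mathbb Ce$. Therefore $\xi\xi^*=e$ and $t=1$.

For $k\in\Lambda$, Proposition 3.3.2 shows that the Fourier support of the unitary $\xi^*v_k\xi\in L\Gamma$ lies in a single coset of $\Gamma_i$, for every $i$. Since $\bigcap_i\Gamma_i=\{e\}$, this support is a single point:
$$\xi^*v_k\xi=\gamma(k)u_{\delta(k)}.$$
Then $\gamma$ is a character and $\delta$ is an injective morphism. It is onto because $\xi^*N\xi=M$. This proves the formula for $\theta$.

Taking $\Lambda=\Gamma$ gives $\mathcal F(L\Gamma)=\{1\}$, and shows that the natural morphism $\mathrm{Char}(\Gamma)\rtimes\mathrm{Out}(\Gamma)\to\mathrm{Out}(L\Gamma)$ is onto. It is injective for every ICC group. $\square$

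*Proof of Corollary 0.2.* Since $\Gamma$ is torsion-free and hyperbolic, $C^*_r(\Gamma)$ has no non-trivial projections ([MY], [Pu]). So $\Lambda$ is torsion-free. Also, $C^*_r(\Gamma)$ has a unique tracial state ([dH]). Hence the isomorphism extends to $L\Lambda\simeq L\Gamma$, and 0.1 applies. $\square$

*Proof of Theorem 0.3.* A cubulated hyperbolic group is virtually special ([A2]), so it virtually embeds in a right-angled Artin group ([HW]). Right-angled Artin groups are virtually RFRS, and RFRS passes to subgroups ([A1]). Hyperbolicity and t-rigidity pass to finite index subgroups. This proves $1^\circ$.

Random groups at density $d<1/6$ are infinite and hyperbolic ([G], [Ol1]), and they are cubulated ([OW]). They are t-rigid by Theorem A.1. This proves $2^\circ$. $\square$

## 5. Free products: factors with prescribed $\mathcal F(M)$

**5.1. Locating t-rigid subfactors.** Let $\mathcal N=*_{j\in J}N_j$ be a countable free product of II$_1$ factors, and put $\tilde{\mathcal N}=\mathcal N*L\mathbb F_2$. Let $\Gamma$ be a non-trivial torsion-free t-rigid hyperbolic group. Assume that $Q=L\Gamma$ is a subfactor of $pM_r(\mathcal N)p$ whose orthogonal complement is a multiple of the coarse $Q$-bimodule. Then $Q$ is irreducible. Moreover $g\mapsto u_g$ is tempered in $pM_r(\tilde{\mathcal N})p$, because $L^2(\tilde{\mathcal N})\ominus L^2(\mathcal N)$ is a multiple of the coarse $\mathcal N$-bimodule.

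**5.1.1. Lemma.** *Let $\beta_n\in\mathrm{Aut}(\tilde{\mathcal N})$ tend to the identity, and assume that each $E_{\mathcal N}\circ\beta_n$ is a positive operator on $L^2(\mathcal N)$. Then $\beta_n\to\mathrm{id}$ uniformly on the unit ball of $Q$.*

*Proof.* Correct $\beta_n$ by unitaries tending to $1$ so that it fixes $p$, and apply 1.2.1. We get $\beta_n(u_g)=\chi_n(g)w_nu_gw_n^*$, with $\|w_n-p\|_2\to0$. Hence $\chi_n(g)$ is close to $\tau(\beta_n(u_g)u_g^*)/\tau(p)\geq 0$, uniformly in $g$. For large $n$, the character $\chi_n$ thus takes all its values near $1$, so it is trivial. Then $\beta_n=\mathrm{Ad}(w_n)$ on $Q$. $\square$

We use two results of [IPP] (Theorems 1.2.1 and 4.3 and the proof of 5.1 in the arXiv version; for the form (b), see also Section 2 of [I]). Let $\mathcal N=\mathcal N'*\mathcal N''$ be a free product of II$_1$ factors.

*(a)* If $Q$ is an irreducible subfactor of an amplification of $\mathcal N$ and $Q\prec\mathcal N'$, then $Q$ is unitarily conjugate into the corresponding amplification of $\mathcal N'$. No diffuse subalgebra of $\mathcal N'$ intertwines into $\mathcal N''$, and a unitary that conjugates such a subalgebra into $\mathcal N'$ lies in $\mathcal N'$.

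*(b)* Let $\{\theta_s\}_s\subset\mathrm{Aut}(\tilde{\mathcal N})$ be the free malleable deformation of [IPP] for this splitting; each $E_{\mathcal N}\circ\theta_s$ is positive on $L^2(\mathcal N)$. If $\theta_s\to\mathrm{id}$ uniformly on the unit ball of $Q$ as $s\to0$, then $Q\prec\mathcal N'$ or $Q\prec\mathcal N''$.

**5.1.2. Proposition.** *$Q$ is unitarily conjugate into an amplification of some $N_j$.*

*Proof.* Suppose first that $J=\mathbb N$, and let $\mathcal N_n=N_1*\cdots*N_n$. Let $u$ be a canonical generator of $L\mathbb F_2$. Let $\beta_n$ be the automorphism equal to the identity on $\mathcal N_n*L\mathbb F_2$ and to $\mathrm{Ad}(u)$ on each $N_j$ with $j>n$. Then $\beta_n\to\mathrm{id}$, and $E_{\mathcal N}\circ\beta_n=E_{\mathcal N_n}$ on $\mathcal N$. By 5.1.1, $Q\prec\mathcal N_n$ for large $n$. By (a), we may thus assume that $J$ is finite.

For finite $J$ with $|J|\ge2$, Lemma 5.1.1, (b) and (a) conjugate $Q$ into a shorter free product. The assumption on $Q$ is inherited, and we conclude by induction. $\square$

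**5.2. Proof of Theorem 0.5.** The complement of $M_i$ in $*_iM_i$ is a multiple of the coarse $M_i$-bimodule. So, after an amplification, 5.1.2 applies to $\theta(M_i)$. It gives $\pi(i)\in J$ such that $\theta(M_i)$ is conjugate into $N^t_{\pi(i)}$. The same argument for $\theta^{-1}$ gives a map $\pi':J\to I$. Composing the two inclusions and using 5.1(a), as in Theorem 6.3 of [IPP], we see that $\pi'=\pi^{-1}$ and that the inclusions are equalities. This proves $1^\circ$.

For $2^\circ$, the case $S=\{1\}$ is contained in 0.1. Otherwise $S$ is infinite, and by [DyR]
$$\big(*_{s\in S}(L\Gamma)^s\big)^t\simeq *_{s\in S}(L\Gamma)^{ts}.$$
So every $t\in S$ lies in the fundamental group. Conversely, if $t$ lies in it, then $1^\circ$ gives $L\Gamma\simeq(L\Gamma)^{ts}$ for some $s\in S$. By 0.1 we get $ts=1$, so $t\in S$.

Cubulated groups have the Haagerup property ([NR]), and this property is preserved by amplifications and free products ([Jo]). $\square$

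## Appendix: Random groups are t-rigid

Fix $m\ge2$ and put $q=2m-1$. Let $S$ be the set of the $2m$ letters $a_i^{\pm1}$. A random group at density $d$ is
$$\Gamma=\langle a_1,\dots,a_m\mid r_1,\dots,r_\nu\rangle,\qquad\nu=\lfloor q^{d\ell}\rfloor,$$
where the $r_i$ are independent uniform cyclically reduced words of length $\ell$. "With overwhelming probability" (w.o.p.) means with probability tending to $1$ as $\ell\to\infty$.

**A.1. Theorem.** *If $0<d<1/4$, then w.o.p. $\Gamma$ is t-rigid.*

We use the following facts, due to Gromov and Ollivier ([Ol1], and Section I.3 of [Ol2]). For every $\varepsilon>0$, w.o.p.:

*(i)* the Cayley graph of $\Gamma$ is $\delta$-hyperbolic with $\delta\le4\ell/(1-2d)$;

*(ii)* every word $W$ that is trivial in $\Gamma$ bounds a van Kampen diagram with at most $|W|/((1-2d-\varepsilon)\ell)$ faces.

Also, a cyclic subword of $r_i$ with prescribed position and length $k\le\ell/2+1$ takes each reduced value with probability $1+O(q^{-\ell/2})$ times the uniform one.

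For $a\in\mathbb Z/\ell\mathbb Z$ and $k\le\ell/2$, let $f_{a,k}=\nu^{-1}\sum_i\delta_{w_i}\in\mathbb C\Gamma$, where $w_i$ is the subword of $r_i$ of length $k$ starting at position $a$. The next lemma is proved by counting diagrams, in the manner of [Ol1] and [Ol3].

**A.2. Lemma.** *If $0<d<1/4$, there is $c>0$ such that w.o.p. $\|\lambda(f_{a,k})\|\le q^{-c\ell}$ for all $a$ and all $k\in[d\ell/2,\ell/2]$.*

*Proof.* Choose $\varepsilon,\eta>0$ with $2(1-2\eta)(1-2d-\varepsilon)>1$. Write $f=f_{a,k}$. For even $n$, let $R_n=(f^*f)^{n/2}(e)$. This is the proportion of tuples $(i_1,\dots,i_n)$ for which
$$W=w_{i_1}^{-1}w_{i_2}\cdots w_{i_{n-1}}^{-1}w_{i_n}$$
is trivial in $\Gamma$. We claim that there is $c_0>0$, independent of $n$, such that for each $n$ and all large $\ell$,
$$\mathbb E\big[R_n\,1_{(ii)}\big]\le\ell^{C_n}q^{-2c_0n\ell}.\tag{A.2.1}$$

The proportion of tuples with at most $(1-\eta)n$ distinct indices is $O_n(\nu^{-\eta n})$. Fix any other tuple. At least $(1-2\eta)n$ of its positions carry an index that occurs only once. If (ii) holds and $W=1$ in $\Gamma$, then $W$ bounds a diagram with $F$ faces, where
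$$F\le\frac{nk}{(1-2d-\varepsilon)\ell}\le n .$$

The edges of the diagram define a pairing on the letters of $W$ and of the $F$ relators, and paired letters are inverse to each other. Mark the initial vertices of the $n$ words and of the $F$ relators. All these words are reduced, so unmarked vertices have degree at least $2$. By Euler's formula, the edges form at most $3n+6F$ arcs whose interior vertices are unmarked and of degree $2$. Each arc pairs two subwords. So there are at most $\ell^{C_n}$ possible pairings.

Suppose that $F_1$ faces are labeled by relators whose index occurs in the tuple, and $F_2=F-F_1$ by other relators. There are $O_n(\nu^{F_2})$ such labelings. Fix a pairing and a labeling. Call a position of the tuple *free* if its index occurs only once and labels no face. There are at least $(1-2\eta)n-F_1$ free positions.

Condition on the relators other than those of the free positions, and reveal the letters of the free words one at a time. At least half of these letters are paired with a letter that is already known, so their values are prescribed. The probability that all paired letters match is therefore at most
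$$2^n\,q^{-k((1-2\eta)n-F_1)/2}.$$
Since $d\ell\le\ell/4$ and $k/2\le\ell/4$, the product of this bound with $\nu^{F_2}$ is at most $2^nq^{\alpha}$, where
$$\alpha=\frac{\ell F}4-\frac{(1-2\eta)nk}2\le-nk\Big(\frac{1-2\eta}2-\frac1{4(1-2d-\varepsilon)}\Big).$$
The last bracket is positive and $k\ge d\ell/2$. This proves (A.2.1). By Markov's inequality, for fixed $n$ we have w.o.p. $R_n\le q^{-c_0n\ell}$ for all $a,k$.

Next we use RD with explicit constants. The proof of RD for $\delta$-hyperbolic groups ([J], [dH]) gives, for $x$ supported on $B_r$,
$$\|\lambda(x)\|\le(2r+1)^{3/2}\,|B_{C(\delta+1)}|\,\|x\|_2,$$
with $C$ an absolute constant. Indeed, the group enters that proof only through the number of points within distance $C(\delta+1)$ of a given point of a geodesic. By (i), $|B_{C(\delta+1)}|\le q^{C_1\ell}$, where $C_1$ depends only on $d$.

Apply this to $x=(f^*f)^p$. It is supported on $B_{p\ell}$ and satisfies $\|x\|_2^2=R_{4p}$. So
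$$\|\lambda(f)\|^{2p}\le(2p\ell+1)^{3/2}\,q^{C_1\ell-2c_0p\ell}.$$
Choosing $p>C_1/c_0$ gives the lemma, with $c=c_0/2$. $\square$

*Proof of Theorem A.1.* We work on the event that A.2 holds, together with the following equidistribution: for each position and each $k<d\ell/2$, the empirical distribution of the $\nu$ subwords of length $k+1$ is within $\ell^{-2}$ in $\ell^1$-norm of the uniform distribution on reduced words. This holds w.o.p., since the expected distance is $O((q^k/\nu)^{1/2}+q^{-\ell/2})=O(q^{-d\ell/4})$.

By A.2, $\Gamma$ is non-amenable. Let $b$ be a cocycle for a tempered representation $\pi$. Since $\|\pi(\mu)\|<1$, we may subtract a coboundary and assume that $\sum_{s\in S}b(s)=0$. Put $\beta=\max_s\|b(s)\|^2$. We show that $\beta=0$.

For a reduced word $w=t_0t_1\cdots t_k$, put
$$\Phi(w)=\mathrm{Re}\,\big\langle\pi(t_0\cdots t_{k-1})b(t_k),\,b(t_0)\big\rangle .$$
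Thus $\Phi(t_0)=\|b(t_0)\|^2$ and $|\Phi|\le\beta$.

Let $r=s_1\cdots s_\ell$ be a relator. Expanding $\langle b(r),b(s_1)\rangle=0$ gives
$$0=\sum_{j=1}^\ell\Phi(w_j(r)),\tag{A.1.1}$$
where $w_j(r)=s_1\cdots s_j$ if $j-1\le\ell/2$, and $w_j(r)=s_j\cdots s_\ell s_1$ otherwise. In the second case we have used that $s_1\cdots s_{j-1}=(s_j\cdots s_\ell)^{-1}$ in $\Gamma$. Each $w_j(r)$ has length $k+1$ with $k\le\ell/2$. We average (A.1.1) over the $\nu$ relators, and distinguish two ranges of $k$.

*Short words: $k<d\ell/2$.* Let $w$ be a uniform reduced word and $k\ge1$. Given $t_0,\dots,t_{k-1}$, the mean of $b(t_k)$ is
$$-q^{-1}b(t_{k-1}^{-1})=q^{-1}\pi(t_{k-1})^{-1}b(t_{k-1}).$$
By induction, the mean of $\Phi$ on reduced words of length $k+1$ is $q^{-k}(2m)^{-1}\sum_s\|b(s)\|^2$. This is non-negative, and it is at least $\beta/2m$ for $k=0$. By equidistribution, the short words contribute at least $\beta/2m-\beta/\ell$.

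*Long words: $k\ge d\ell/2$.* Sort the relators according to the first letter $s$ and the last letter $t$ of $w_j(r)$. The average of $\Phi(w_j(r))$ then becomes
$$\sum_{s,t\in S}\mathrm{Re}\,\langle\pi(f^{s,t})b(t),b(s)\rangle,$$
where $0\le f^{s,t}\le f_{a,k}$ for a suitable position $a$. Since $\pi$ is tempered, A.2 gives
$$\|\pi(f^{s,t})\|\le\|\lambda(f^{s,t})\|\le\|\lambda(f_{a,k})\|\le q^{-c\ell}.$$
So the long words contribute at most $\ell(2m)^2q^{-c\ell}\beta$ in absolute value.

Altogether,
$$0\ge\beta\Big(\frac1{2m}-\frac1\ell-\ell(2m)^2q^{-c\ell}\Big).$$
For large $\ell$ the bracket is positive, so $\beta=0$. The event on which we worked does not depend on $\pi$. Hence $\Gamma$ is t-rigid. $\square$
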